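\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Wg}{Wg}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\msc}{m_{\mathrm{sc}}}
\newcommand{\rsc}{\rho_{\mathrm{sc}}}
\newcommand{\Treg}{\Theta_{\mathrm{reg}}}
\newcommand{\Tirr}{\Theta_{\mathrm{irr}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

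\begin{document}

\title{Eigenvalue statistics of random quantum expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We study the random quantum expander of Hastings, the channel on
  $N\times N$ matrices which averages the conjugations by $r$
  independent Haar unitaries and by their inverses.  We prove that when
  $r$ grows like any positive power of $N$, the correlations of the
  eigenvalues near each fixed energy in the bulk converge to those of
  the Gaussian Orthogonal Ensemble.  We also prove that every
  eigenvector, regarded as a matrix, has the smallest possible Schatten
  $4$-norm up to a logarithmic factor.  The proof integrates by parts on
  the unitary group and sorts the resulting traces into regular ones,
  which reproduce the Gaussian ensemble, and irregular ones, which are
  negligible on delocalized vectors.  Delocalization follows from a
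  Weingarten expansion combined with concentration of measure.
\end{abstract}

\maketitle

\section{Introduction}

Quantum expanders are quantum channels with few Kraus operators and a
large spectral gap.  They are the counterpart of expander graphs in
quantum information \cite{BST,Has} and in the theory of operator spaces
\cite{Pis}.  As with graphs, the simplest examples are random.  Hastings
\cite{Has} replaced the permutations which generate a random regular
graph by Haar distributed unitaries acting by conjugation, and showed
that the second eigenvalue of the resulting channel tends to the
Ramanujan value.

For random regular graphs the spectrum is understood on a much finer
scale.  Jakobson, Miller, Rivin and Rudnick \cite{JMRR} conjectured that
neighboring eigenvalues are correlated as in the Gaussian Orthogonal
Ensemble (GOE).  This was proved first for degrees growing like a power
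of the size \cite{BHKY}, and in 2026 for polylogarithmic \cite{BH} and
for fixed degrees \cite{HHW,OAI}.  For random channels, agreement with
the Gaussian ensembles has been expected at least since the numerical
work of Bruzda, Cappellini, Sommers and \.Zyczkowski \cite{BCSZ}.  The
theorems known to us, however, concern the limiting density and the
extreme eigenvalues.  We know of no result about the correlations of
individual eigenvalues of a random quantum expander, for any degree.

One obstacle is a shortage of randomness.  The channel is a symmetric
matrix of size about $N^2$, so it has about $N^4/2$ entries, but they are
all functions of $rN^2$ parameters.  For $r\ll N^2$ its distribution is
carried by a set of very high codimension.

A similar obstacle appears in the work of Berkolaiko and Booton
\cite{BB}.  They studied the Circular Orthogonal Ensemble multiplied by
a permutation matrix, which also occupies a thin subset of the space of
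the ensemble it imitates.  They divided its Weingarten expansion into
\emph{regular} terms, which occur for the reference ensemble as well, and
\emph{irregular} terms.  The regular terms were never enumerated.  Their
total was read off from an average that is known exactly, and only the
irregular terms were examined in detail.

We borrow their terminology for an analogous division.  Moments of fixed order cannot resolve single
eigenvalues, so we apply it to an integration by parts formula instead,
which plays the role of the orthogonality relations of Weingarten
calculus.  The regular terms then give the corresponding formula for the
GOE.  The irregular terms are small provided the eigenvectors of the
channel are far from matrices of low rank, and most of the work lies in
proving that they are.  The outcome is GOE statistics for all degrees
that grow like a power of $N$.

\section{Summary of the main results}

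Let $U=(U_1,\ldots,U_r)$ be independent Haar distributed elements of the
unitary group $U(N)$.  The random quantum expander of degree $2r$ is the
map
\begin{equation}
  \label{eq:Phi}
  \Phi(w)=\frac1{2r}\sum_{s=1}^r\left(U_swU_s^*+U_s^*wU_s\right)
\end{equation}
on the space $M_N$ of complex $N\times N$ matrices.  It fixes the
identity and preserves the real space $\cH$ of traceless Hermitian
matrices.  We give $\cH$ the inner product $\langle a,b\rangle=\Tr(ab)$
and put
\begin{equation}
  \label{eq:X}
  d=\dim\cH=N^2-1,\qquad X=\sqrt{2r}\,\Phi|_{\cH}.
\end{equation}
Then $X$ is a real symmetric operator.  Its eigenvalues are the
nontrivial eigenvalues of $\Phi$, rescaled so that their limiting density
for $r\to\infty$ is $\rsc(E)=\frac1{2\pi}\sqrt{4-E^2}$.  Throughout the
paper we fix $\epsilon\in(0,1]$ and assume that
\begin{equation}
  \label{eq:range}
  N^{\epsilon}\le r\le N^{1/\epsilon}.
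\end{equation}

For a symmetric operator $H$ on $\cH$ with eigenvalues
$\lambda_1,\ldots,\lambda_d$ and a function $O$ on $\mathbb{R}^\ell$, let
\begin{equation}
  \label{eq:S}
  S_O(H;E,\rho)=\sum_{i_1,\ldots,i_\ell\ \mathrm{distinct}}
  O\big(d\rho(\lambda_{i_1}-E),\ldots,d\rho(\lambda_{i_\ell}-E)\big).
\end{equation}
If $W$ is a GOE matrix of size $d$, the expectation of
$S_O(W;0,\rsc(0))$ tends to $\int O R_\ell$, where $R_\ell$ is the
$\ell$-point correlation function of the $\mathrm{Sine}_1$ process of
unit intensity \cite{Meh}.  Our main result says that the quantum
expander has the same limit.

\begin{theorem}
  \label{thm:main}
  Assume \eqref{eq:range}.  For every $E\in(-2,2)$, every $\ell\ge1$ and
  every continuous compactly supported $O\colon\mathbb{R}^\ell\to\mathbb{R}$,
  \begin{equation}
    \label{eq:main}
    \lim_{N\to\infty}\E\,S_O\big(X;E,\rsc(E)\big)
    =\int_{\mathbb{R}^\ell}O(x)R_\ell(x)\,dx.
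  \end{equation}
\end{theorem}

No average over the energy $E$ is taken in \eqref{eq:main}.  The proof
rests on the following description of the eigenvectors and of the density
on small scales.  We denote by $\msc$ the Stieltjes transform of $\rsc$.

\begin{theorem}
  \label{thm:local}
  Assume \eqref{eq:range} and fix $\kappa,\delta,D>0$.  For large $N$,
  the following hold with probability at least $1-N^{-D}$.
  \begin{enumerate}
  \item Every eigenvector $u\in\cH$ of $X$ with $\Tr u^2=1$ satisfies
    \begin{equation}
      \label{eq:deloc}
      \Tr u^4\le\frac{\log^4N}{N}.
    \end{equation}
  \item For all $z=E+i\eta$ with $|E|\le2-\kappa$ and
    $1/d\le\eta\le\log N$, the eigenvalues of $X$ satisfy
    \begin{equation}
      \label{eq:locallaw}
      \bigg|\frac1d\sum_{i=1}^d\frac1{\lambda_i-z}-\msc(z)\bigg|
      \le N^\delta\left(\frac1{r^{1/4}}+\frac1{d\eta}\right).
    \end{equation}
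  \end{enumerate}
\end{theorem}

Since $\Tr u^4\ge1/N$ whenever $\Tr u^2=1$, the bound \eqref{eq:deloc}
is optimal apart from the logarithm.  If $u$ is viewed as a state in
$\mathbb{C}^N\otimes\mathbb{C}^N$, it says that the second R\'enyi
entropy of entanglement is within $4\log\log N$ of its maximum $\log N$.

The lower bound in \eqref{eq:range} is the one under which the result for
graphs was first obtained \cite{BHKY}.  We do need it: the case of
bounded or subpolynomial $r$ is not settled here, and neither are the
fluctuations at the edge of the spectrum.

\subsection{Related results}

The closest earlier results on the model \eqref{eq:Phi} are those of
Hastings \cite{Has}, the norm bounds of Pisier \cite{Pis}, which are
uniform in $r$, and the strong convergence theorem of Bordenave and
Collins \cite{BC}.  Gonz\'alez-Guill\'en, Junge and Nechita \cite{GJN}
bounded the gap of channels built from Haar isometries.  Lancien,
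Oliveira Santos and Youssef \cite{LOY} found the limiting density for
channels with Hermitian Kraus operators, which is the semicircle when
the number of these operators grows.  All of these results describe the
spectrum on a scale much larger than the spacing $N^{-2}$.

Guionnet, Huang and Wang \cite{GHW} recently proved bulk universality for
noncomposite polynomials in Wigner matrices, using the characterization
of the limit by loop equations due to Bourgade and Huang \cite{BH}.
There the matrix is linearized with coefficients of fixed size.  In
$\sum_sU_s\otimes\overline{U}_s$ the ``coefficient'' $\overline{U}_s$ is
as large as $U_s$ and is determined by it, so these results do not apply.

Several tools in our proof come from elsewhere.  The overall plan of a
local law, a short Ornstein--Uhlenbeck flow and the universality of Dyson
Brownian motion is the standard one \cite{EY}, and for the last step we
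quote Landon, Sosoe and Yau \cite{LSY}.  Gaussian approximation of
eigenfunctions of a Laplacian through their gradients is an idea from
Stein's method \cite{Mec}.  The recursive moment estimate in
Lemma~\ref{lem:sce} follows \cite{LS,HKR}.  Net arguments like the one in
Appendix~\ref{sec:uniform} were used for random channels in \cite{HLSW},
and $L^p$ bounds on spectral windows of regular graphs appear in
\cite{BL}.  We have not seen the argument of
Proposition~\ref{prop:quasi} before.

\subsection{Notation}

For $w\in M_N$ we write $\sigma_1(w)\ge\cdots\ge\sigma_N(w)$ for the
singular values, $\|w\|_p$ for the Schatten norms, $\|w\|$ for the
operator norm, and $w^s=U_swU_s^*$.  The form $\langle a,b\rangle=\Tr(ab)$
is extended bilinearly to $M_N$.  The symbol $\tr$ denotes the
unnormalized trace of an operator on $\cH$, and $\|\cdot\|_{p\to q}$ is
the norm of an operator between two Schatten classes.

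Let $H$ be a symmetric operator on $\cH$, with eigenvalues $\lambda_i$
and orthonormal eigenvectors $u_i\in\cH$.  For a function $f$ on
$\mathbb{R}$ we define an operator on $M_N$ and an element of $M_N$ by
\begin{equation}
  \label{eq:Gamma}
  f(H)w=\sum_if(\lambda_i)\langle u_i,w\rangle u_i,\qquad
  \Gamma(f)=\sum_if(\lambda_i)\,u_i^2.
\end{equation}
Given $z=E+i\eta$ with $\eta>0$, we put $G(\lambda)=(\lambda-z)^{-1}$,
$G_i=G(\lambda_i)$ and $m=m(z)=\frac1d\sum_iG_i$.

We denote by $W$ a GOE operator on $\cH$, independent of $U$.  It is
centered Gaussian, and the covariance of $\langle a,Wb\rangle$ and
$\langle a',Wb'\rangle$ is
\begin{equation}
  \label{eq:K0}
  K_0(a,b;a',b')=\frac{\langle a,a'\rangle\langle b,b'\rangle
    +\langle a,b'\rangle\langle b,a'\rangle}{d}.
\end{equation}
We will use the flow and the small parameter
\begin{equation}
  \label{eq:flow}
  X_t=e^{-t/2}X+\sqrt{1-e^{-t}}\,W,\qquad \theta=r^{-1/4}\log^5N.
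\end{equation}

An event holds \emph{with overwhelming probability} if, for every $D$,
its probability is at least $1-N^{-D}$ for large $N$.  For example,
$\|W\|\le3$ with overwhelming probability.  We write $A\prec B$ if, for
every $\delta>0$, $|A|\le N^\delta B$ with overwhelming probability.
Such statements are uniform in $t$ and $z$ in the indicated ranges.  The
constants $c,C>0$ may depend on $\epsilon$ and on other fixed parameters,
and $N$ is always assumed large.

\section{Deriving the statistics of a quantum expander}

\subsection{The case of a single unitary}

It is useful to see first how both theorems fail when $r=1$.  If $U_1$
has eigenvectors $e_p$ with eigenvalues $e^{i\varphi_p}$, then for $p<q$
the two matrices
\begin{equation*}
  \frac{e_pe_q^*+e_qe_p^*}{\sqrt2},\qquad
  \frac{i(e_pe_q^*-e_qe_p^*)}{\sqrt2}
\end{equation*}
are eigenvectors of $X$ with the common eigenvalue
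$\sqrt2\cos(\varphi_p-\varphi_q)$.  Thus the eigenvalues do not repel,
and these eigenvectors have rank two and $\Tr u^4=1/2$.  We will see that
for large $r$ a bound on $\Tr u^4$ is the only information about the
eigenvectors that Theorem~\ref{thm:main} requires.

\subsection{Integration by parts}

Let $(T_\alpha)$ be an orthonormal basis of the space of all Hermitian
$N\times N$ matrices.  Let $\partial_{s\alpha}$ be the derivative at
$y=0$ along the curve which replaces $U_s$ by $e^{iyT_\alpha}U_s$.  For
$a,b,a',b'\in\cH$ define
\begin{equation}
  \label{eq:Kdef}
  Y_{s\alpha}=\frac{\partial_{s\alpha}X}{\sqrt{2N}},\qquad
  K(a,b;a',b')=\sum_{s,\alpha}\langle a,Y_{s\alpha}b\rangle
  \langle a',Y_{s\alpha}b'\rangle.
\end{equation}
We write $DF(H)[Y]$ for the derivative of a function $F$ at $H$ in the
direction $Y$.

\begin{lemma}
  \label{lem:ibp}
  For every smooth scalar function $F$,
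  \begin{equation}
    \label{eq:ibp}
    \E\big[X\,F(X)\big]=\E\sum_{s,\alpha}Y_{s\alpha}\,DF(X)[Y_{s\alpha}].
  \end{equation}
  Moreover, $\E K=K_0$ and
  \begin{equation}
    \label{eq:Kformula}
    K(a,b;a',b')=-\frac1{4Nr}\sum_{s=1}^r
    \Tr\Big(\big([b^s,a]+[a^s,b]\big)\big([b'^s,a']+[a'^s,b']\big)\Big).
  \end{equation}
\end{lemma}

\begin{proof}
  We have
  $\langle a,Xb\rangle=(2r)^{-1/2}\sum_s(\Tr(ab^s)+\Tr(ba^s))$ and
  $\partial_{s\alpha}b^s=i[T_\alpha,b^s]$.  Since
  $\sum_\alpha T_\alpha wT_\alpha=(\Tr w)I$ for all $w$, and $\Tr b=0$,
  \begin{equation*}
    \sum_\alpha\partial_{s\alpha}^2b^s
    =-\sum_\alpha[T_\alpha,[T_\alpha,b^s]]=-2Nb^s.
  \end{equation*}
  Hence $\sum_{s,\alpha}\partial_{s\alpha}^2X=-2NX$.  Multiplying by
  $F(X)$ and integrating by parts against Haar measure gives
  \eqref{eq:ibp}.  Formula \eqref{eq:Kformula} follows from
  $\partial_{s\alpha}\Tr(ab^s)=\Tr(T_\alpha\,i[b^s,a])$ by summing over
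  $\alpha$.

  Taking $F(X)=\langle a',Xb'\rangle$ in \eqref{eq:ibp} shows that
  $\E K(a,b;a',b')=\E\langle a,Xb\rangle\langle a',Xb'\rangle$.  The
  action of $U(N)$ on traceless matrices is irreducible, so Schur's
  orthogonality relations give
  \begin{equation}
    \label{eq:schur}
    \E\langle a,b^s\rangle=0,\qquad
    \E\langle a,b^s\rangle\langle a',b'^s\rangle
    =\frac{\langle a,a'\rangle\langle b,b'\rangle}{d}.
  \end{equation}
  Together with the independence of the $U_s$, this yields $\E K=K_0$.
\end{proof}

The GOE can be written as $W=\sum_jg_jY^0_j$ with independent standard
Gaussians $g_j$ and deterministic $Y_j^0$.  It satisfies \eqref{eq:ibp}
with the directions $Y^0_j$, and the form \eqref{eq:Kdef} built from
these directions is $K_0$.  Consequently, for $F$ with polynomially
bounded derivatives, $X_t$ satisfies \eqref{eq:ibp} with the directions
$e^{-t/2}Y_{s\alpha}$ and $\sqrt{1-e^{-t}}\,Y_j^0$.  The corresponding
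form is
\begin{equation}
  \label{eq:Kt}
  K_t=K_0+e^{-t}(K-K_0).
\end{equation}

\subsection{Regular and irregular terms}

Expanding the commutators in \eqref{eq:Kformula} produces sixteen traces
for each $s$.  Each has four factors, two of which are conjugated by
$U_s$.

\begin{definition}
  Such a trace is \emph{regular} if its two conjugated factors are
  neighbors in the cyclic order, and \emph{irregular} otherwise.  We put
  \begin{equation*}
    \Treg(a,b)=\frac1r\sum_{s=1}^r\Tr(ab^s),\qquad
    \Tirr(w_1,w_2,w_3,w_4)=\frac1r\sum_{s=1}^r\Tr(w_1w_2^sw_3w_4^s).
  \end{equation*}
\end{definition}

After averaging over $s$, the eight regular traces have the form
$\Treg(w_1w_2,w_3w_4)$ and the eight irregular ones have the form
$\Tirr(w_1,w_2,w_3,w_4)$.

\begin{remark}
  Since $\E\Treg(a,b)=\Tr a\Tr b/N$, the regular traces contribute
  $(1-N^{-2})K_0$ to $\E K$.  As in \cite{BB}, an exactly known total
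  spares us the second computation: by Lemma~\ref{lem:ibp}, the irregular
  traces contribute $N^{-2}K_0$.
\end{remark}

We will evaluate $K$ on eigenvectors, which depend on $U$.  We therefore
need to compare $K$ with its mean for all arguments simultaneously.  The
proof of the next lemma is given in Appendix~\ref{sec:uniform}.

\begin{lemma}
  \label{lem:uniform}
  Let $\cA\subset U(N)^r$ be the set on which, for all
  $a,b,w_1,\ldots,w_4\in M_N$,
  \begin{align}
    \label{eq:unifreg}
    \big|(\Treg-\E\Treg)(a,b)\big|&\le r^{-1/2}\log^3N\,\|a\|_2\|b\|_2,\\
    \label{eq:unifirr}
    \big|(\Tirr-\E\Tirr)(w_1,w_2,w_3,w_4)\big|
    &\le\theta\,\|w_1\|_4\|w_2\|_4\|w_3\|_4\|w_4\|_4.
  \end{align}
  Then $U\in\cA$ with overwhelming probability.
\end{lemma}

Since $\|w_1w_2\|_2\le\|w_1\|_4\|w_2\|_4$, on $\cA$ we have
\begin{gather}
  \label{eq:norm}
  \|X\|\le2\log^3N,\\
  \label{eq:mixing}
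  \frac1r\sum_{s=1}^r\|vU_sw\|_2^2=\Treg(v^*v,ww^*)
  \le\frac{\|v\|_2^2\|w\|_2^2}{N}+\theta\,\|v\|_4^2\|w\|_4^2,\\
  \label{eq:Kclose}
  \big|(K-K_0)(a,b;a',b')\big|
  \le\frac{4\theta}{N}\,\|a\|_4\|b\|_4\|a'\|_4\|b'\|_4.
\end{gather}
For vectors satisfying \eqref{eq:deloc}, the right-hand side of
\eqref{eq:Kclose} is smaller than $1/d$ by a power of $N$.  Until
\eqref{eq:deloc} has been proved, we will use an averaged version of this
bound.

\begin{lemma}
  \label{lem:weighted}
  Let $U\in\cA$ and let $H$ be any symmetric operator on $\cH$.  For
  complex functions $f$ and $g$, each of the sums
  \begin{equation*}
    \sum_{i,j}f(\lambda_i)g(\lambda_j)(K-K_0)(u_i,u_j;u_i,u_j),\qquad
    \sum_{i,j}f(\lambda_i)g(\lambda_j)(K-K_0)(u_i,u_i;u_j,u_j)
  \end{equation*}
  has modulus at most $C\theta N^{-1}\|\Gamma(|f|)\|_2\|\Gamma(|g|)\|_2$.
\end{lemma}

\begin{proof}
  Splitting $f$ and $g$ into four parts each, we may assume that
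  $f,g\ge0$.  Let $\xi=\sum_i\xi_i\sqrt{f(\lambda_i)}\,u_i$ and
  $\zeta=\sum_j\zeta_j\sqrt{g(\lambda_j)}\,u_j$, where $\xi_i,\zeta_j$ are
  auxiliary independent standard Gaussians.  The two sums are the
  averages of $(K-K_0)(\xi,\zeta;\xi,\zeta)$ and
  $(K-K_0)(\xi,\xi;\zeta,\zeta)$ over these Gaussians.  By Wick's formula
  and the inequality
  \begin{equation}
    \label{eq:crossing}
    |\Tr(u_iu_ju_iu_j)|\le\|u_iu_j\|_2^2=\Tr(u_i^2u_j^2),
  \end{equation}
  the average of $\|\xi\|_4^4$ is at most $3\|\Gamma(f)\|_2^2$, and
  similarly for $\zeta$.  Now apply \eqref{eq:Kclose}.
\end{proof}

\subsection{Spectral windows}

We attach three quantities to a symmetric operator $H$ on $\cH$ and a
scale $\eta>0$.  In each of them the supremum is over the intervals
$J=[E-\eta,E+\eta]$, $E\in\mathbb{R}$:
\begin{equation*}
  \nu(\eta)=\sup_J\frac{\#\{i:\lambda_i\in J\}}{d\eta},\qquad
  \gamma(\eta)=\sup_J\frac{\|\Gamma(1_J)\|_2}{N^{3/2}\eta},\qquad
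  \beta(\eta)=\sup_J\frac{\|1_J(H)\|_{2\to4}^2}{\eta}.
\end{equation*}
The first bounds the density of eigenvalues.  The second measures the
delocalization of the eigenvectors in a window on average, and the third
measures it for the worst vector in their span.

\begin{lemma}
  \label{lem:windows}
  The quantities $\nu$, $\gamma$ and $\beta$ have the following properties.
  \begin{enumerate}
  \item If $\chi$ is any one of them and $\eta\le\eta'$, then
    $\chi(\eta')\le2\chi(\eta)$ and
    $\chi(\eta)\le(\eta'/\eta)\chi(\eta')$.
  \item We have $\nu\le2\gamma$ and $\gamma\le\beta$.  If
    $\|u_i\|_4^2\le LN^{-1/2}$ for all $i$, then $\gamma\le L\nu$.
  \item Let $z=E+i\eta$ with $\eta\ge1/d$ and $\|H\|+|z|\le N^C$.  Put
    $l_1=\log N$ and $l_p=\eta^{1-p}$ for $p=2,3$.  Then
    \begin{equation*}
      \frac1d\sum_i|G_i|^p\le C\nu(\eta)\,l_p,\qquad
      \|\Gamma(|G|^p)\|_2\le CN^{3/2}\gamma(\eta)\,l_p,
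    \end{equation*}
    and $\|f(H)\|_{4/3\to4}\le C\beta(\eta)\log N$ whenever $|f|\le|G|$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  For $h\ge0$, duality gives
  $\|h(H)\|_{4/3\to4}=\|\sqrt h(H)\|_{2\to4}^2=\|\sqrt h(H)\|_{4/3\to2}^2$.
  If $|f|\le h$, then $f=\sqrt h\,(f/h)\sqrt h$, and so
  $\|f(H)\|_{4/3\to4}\le\|h(H)\|_{4/3\to4}$.  It follows that the three
  functionals $\sum_ih(\lambda_i)$, $\|\Gamma(h)\|_2$ and
  $\|h(H)\|_{4/3\to4}$ are monotone and subadditive in $h\ge0$.  This
  gives (1), since an interval of length $2\eta'$ is covered by at most
  $2\eta'/\eta$ intervals of length $2\eta$.  It also gives (3), since on
  the spectrum of $H$
  \begin{equation*}
    |G|^p\le C\sum_{0\le j\le C\log N}(2^j\eta)^{-p}\,
    1_{[E-2^j\eta,\,E+2^j\eta]}.
  \end{equation*}

  For (2), the number of eigenvalues in $J$ is
  $\Tr\Gamma(1_J)\le\sqrt N\|\Gamma(1_J)\|_2$, whence $\nu\le2\gamma$.
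  If $y\in\mathbb{C}^N$ is a unit vector and $e_p$ is the standard basis,
  then each $ye_p^*$ has all Schatten norms equal to $1$, and
  \begin{equation*}
    y^*\Gamma(1_J)y=\sum_{\lambda_i\in J}\|u_iy\|^2
    =\sum_{p=1}^N\|1_J(H)(ye_p^*)\|_2^2\le N\eta\,\beta(\eta).
  \end{equation*}
  Hence $\gamma\le\beta$.  The last claim follows from the triangle
  inequality and $\|u_i^2\|_2=\|u_i\|_4^2$.
\end{proof}

A rough bound on $\gamma$ is enough to determine the density on the same
scale.

\begin{lemma}
  \label{lem:sce}
  Let $H=X_t$ with $0\le t\le1$, let $1/d\le\eta\le\log N$, and put
  $\vartheta=\theta+(d\eta)^{-1}$.  If $\gamma(\eta)\prec B$ for a
  deterministic $B\in[1,N]$, then
  \begin{equation}
    \label{eq:sce}
    \sup_{|E|\le\log^4N}\big|1+zm(z)+m(z)^2\big|\prec B^2\vartheta.
  \end{equation}
  If in addition $B^2\vartheta\le N^{-c}$, then $\nu(\eta)\le4$ with
  overwhelming probability.
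\end{lemma}

\begin{proof}
  Fix $z$, write $P=1+zm+m^2$, and let $F=P^{p-1}\overline{P}^{\,p}$ for
  a fixed integer $p\ge1$.  Note that $1+zm=\frac1d\tr(HG(H))$.  We apply
  \eqref{eq:ibp} for $X_t$ to the entries of $G(H)F$.  With $Y$ running
  over the directions described above \eqref{eq:Kt}, this gives
  \begin{equation}
    \label{eq:loop}
    \E\big[(1+zm)F\big]
    =-\frac1d\,\E\Big[F\sum_{i,j}G_iG_jK_t(u_i,u_j;u_i,u_j)\Big]
    +\frac1d\,\E\sum_Y\tr\big(YG(H)\big)\,DF[Y].
  \end{equation}
  We have $K_0(u_i,u_j;u_i,u_j)=(1+\delta_{ij})/d$.  Therefore, by
  Lemmas~\ref{lem:weighted} and~\ref{lem:windows},
  \begin{equation*}
    \frac1d\sum_{i,j}G_iG_jK_t(u_i,u_j;u_i,u_j)-m^2
    \prec\frac{B}{d\eta}+\theta B^2\le B^2\vartheta.
  \end{equation*}
  Next, $DP[Y]=-(z+2m)\frac1d\tr(YG(H)^2)$ and $z+2m\prec B$.  Since
  $K_0(u_i,u_i;u_j,u_j)=2\delta_{ij}/d$, the same two lemmas give
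  \begin{align*}
    \frac1{d^2}\sum_Y\tr\big(YG(H)\big)\tr\big(YG(H)^2\big)
    &=\frac1{d^2}\sum_{i,j}G_iG_j^2K_t(u_i,u_i;u_j,u_j)\\
    &\prec\frac{B}{(d\eta)^2}+\frac{\theta B^2}{d\eta}\le B^2\vartheta^2.
  \end{align*}
  The bound is unchanged if $G_j$ is replaced by $\overline{G}_j$, which
  covers the derivative of $\overline P$.

  All quantities in \eqref{eq:loop} are bounded deterministically by
  powers of $N$, so the exceptional events are harmless.  Thus, for any
  $\delta,D>0$ and large $N$,
  \begin{equation*}
    \E|P|^{2p}\le N^\delta B^2\vartheta\,\E|P|^{2p-1}
    +\big(N^\delta B^2\vartheta\big)^2\,\E|P|^{2p-2}+N^{-D}.
  \end{equation*}
  Young's inequality gives $\E|P|^{2p}\le C(N^\delta B^2\vartheta)^{2p}$,
  and Markov's inequality gives $P\prec B^2\vartheta$.  As $P$ is
  Lipschitz in $z$ with a constant polynomial in $N$, a union bound over
  a fine grid proves \eqref{eq:sce}.

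  Finally, $P=(m-\msc)(m-1/\msc)$, where $|\msc|\le1$ and
  $\Im(1/\msc)<0$.  So $|P|\le1$ implies $\Im m\le2$, and then
  $[E-\eta,E+\eta]$ contains at most $2d\eta\Im m\le4d\eta$ eigenvalues.
  By \eqref{eq:norm} and $\|W\|\le3$, the intervals with $|E|>\log^4N$
  contain none.
\end{proof}

\subsection{Approximate eigenvectors}

We now go in the opposite direction and deduce delocalization from a
bound on the density.  The starting point is an estimate for the
resolvent applied to a randomly rotated matrix.  It comes from a
classification of the terms in a Weingarten sum, which is carried out in
Appendix~\ref{sec:fourth}.

\begin{lemma}
  \label{lem:fourth}
  Let $H$ and $z=E+i\eta$ be deterministic and as in
  Lemma~\ref{lem:windows}(3).  Let $1\le k\le N$, and let $x\in\cH$
  satisfy $\|x\|_2\le1$ and $\|x\|\le2k^{-1/2}$.  If $V$ is Haar
  distributed in $U(N)$, then $v=G(H)(VxV^*)$ satisfies
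  \begin{equation*}
    \E\|v\|_2^2\le\frac{C\nu(\eta)}{\eta},\qquad
    \E\|v\|_4^4\le\frac{C\beta(\eta)^2}{N\eta^2}
    +\frac{C\beta(\eta)^4\log^4N}{k}.
  \end{equation*}
\end{lemma}

To bound the $k$-th singular value of an eigenvector we must test it
against a matrix $x$ of rank $k$ which depends on $U$.  For such an $x$
the lemma says nothing.  Concentration of measure, however, provides a
nearby tuple $U'$ for which $x$ behaves like a randomly rotated matrix.
We will use the resolvent of $U'$, and control the passage from $U'$ to
$U$ by \eqref{eq:mixing}.

\begin{proposition}
  \label{prop:quasi}
  Let $N^{-1/2}\le\eta\le1$ and $1\le B\le N^{\epsilon/20}$.  Suppose
  that, for $H=X$, the event $\Omega=\{\beta(\eta)\le B,\ \nu(\eta)\le4\}$
  has probability at least $9/10$.  Then, with overwhelming probability,
  \begin{equation}
    \label{eq:quasi}
    \|w\|_4^2\le\eta\log^2N
  \end{equation}
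  for all $w\in\cH$ such that $\|w\|_2=1$ and $\|(X-E)w\|_2\le\eta$ for
  some real $E$.  In particular, $\beta(\eta)\le2\log^2N$ with
  overwhelming probability.
\end{proposition}

\begin{proof}
  For each $k\le N$ choose an $N^{-10}$-net, in operator norm, of the set
  of Hermitian matrices $x$ of rank at most $k$ with $\|x\|\le k^{-1/2}$.
  By \eqref{eq:net} it may be taken inside this set and of size at most
  $e^{CNk\log N}$.  Fix $k$, a point $x$ of the net, and a point $E$ of
  the grid $\eta\mathbb{Z}\cap[-N,N]$.  Let $x^\circ$ be the traceless
  part of $x$, so that $\|x^\circ\|_2\le1$ and
  $\|x^\circ\|\le2k^{-1/2}$, and put $z=E+i\sqrt k\,\eta$.

  For a tuple $U'$, let $X'$ be the operator \eqref{eq:X} built from it.
  Let $\cG=\cG(k,x,E)$ be the set of those $U'\in\cA$ for which
  $v=(X'-z)^{-1}x^\circ$ satisfies
  \begin{equation}
    \label{eq:good}
    \|v\|_2^2\le\frac{C_1}{\sqrt k\,\eta},\qquad
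    \|v\|_4^2\le\frac{C_1B^2\log^2N}{\sqrt k}.
  \end{equation}
  We claim that $\Prob(\cG)\ge1/2$ for a large constant $C_1$.  Haar
  measure and the event $\Omega$ are invariant under the simultaneous
  conjugation $U'_s\mapsto V^*U'_sV$.  On the Schatten norms of $v$, this
  conjugation has the same effect as replacing $x^\circ$ by
  $Vx^\circ V^*$.  Averaging over $V$, and using Lemma~\ref{lem:fourth}
  on the scale $\sqrt k\,\eta$, Lemma~\ref{lem:windows}(1) and
  $N\eta^2\ge1$, we get
  \begin{equation*}
    \E\big[1_\Omega\|v\|_2^2\big]\le\frac{C}{\sqrt k\,\eta},\qquad
    \E\big[1_\Omega\|v\|_4^4\big]\le\frac{CB^4\log^4N}{k}.
  \end{equation*}
  The claim follows from Markov's inequality and Lemma~\ref{lem:uniform}.

  By \eqref{eq:concsets}, the probability that
  $\dist(U,\cG)^2\ge C_2k\log N$ is at most $Ce^{-cC_2Nk\log N}$.  For
  large $C_2$ this survives a union bound over $k$, $x$ and $E$.  Hence,
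  with overwhelming probability, $U\in\cA$ and every set $\cG(k,x,E)$
  contains a tuple $U'$ with
  \begin{equation}
    \label{eq:near}
    \sum_{s=1}^r\|U_s-U_s'\|_2^2\le C_2k\log N.
  \end{equation}
  The rest of the argument is deterministic.

  Let $w$ be as in the statement.  By \eqref{eq:norm} there is a grid
  point $E$ with $\|(X-E)w\|_2\le2\eta$.  Given $k$ and $x$, take $U'$ as
  in \eqref{eq:near} and the corresponding $v$.  Since $w$ is traceless
  and $X'$ is symmetric,
  \begin{equation}
    \label{eq:split}
    \langle x,w\rangle=\langle(X'-z)v,w\rangle
    =\langle v,(X-z)w\rangle+\langle v,(X'-X)w\rangle.
  \end{equation}
  We have $\|(X-z)w\|_2\le3\sqrt k\,\eta$, so \eqref{eq:good} gives
  $|\langle v,(X-z)w\rangle|^2\le C\sqrt k\,\eta$.  For the last term of
  \eqref{eq:split} we use
  \begin{equation*}
    \big|\Tr(vU_s'wU_s'^*)-\Tr(vU_swU_s^*)\big|
    \le\|U_s'-U_s\|_2\big(\|v^*U_s'w\|_2+\|vU_sw\|_2\big)
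  \end{equation*}
  and the same inequality with $v$ and $w$ interchanged.  We sum over $s$
  by the Cauchy--Schwarz inequality and apply \eqref{eq:near}, and then
  \eqref{eq:mixing} for both $U$ and $U'$.  The result is
  \begin{align*}
    |\langle v,(X'-X)w\rangle|^2
    &\le Ck\log N\left(\frac{\|v\|_2^2}{N}
      +\theta\,\|v\|_4^2\|w\|_4^2\right)\\
    &\le C\sqrt k\,\log N\left(\eta+\theta B^2\log^2N\,\|w\|_4^2\right),
  \end{align*}
  where we used \eqref{eq:good} and $(N\eta)^{-1}\le\eta$.  Denote the
  last bracket by $Q$.  We have shown that
  $|\langle x,w\rangle|^2\le C\sqrt k\,Q\log N$ for all $x$ in the net.

  Let $y_1,\ldots,y_k$ be orthonormal eigenvectors of the matrix $w$
  belonging to its $k$ eigenvalues of largest modulus.  For a suitable
  choice of signs, $x=k^{-1/2}\sum_j\pm y_jy_j^*$ satisfies
  $\langle x,w\rangle\ge\sqrt k\,\sigma_k(w)$.  Moving $x$ to the net
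  changes $\langle x,w\rangle$ by at most $N^{-9}$.  Therefore
  $\sigma_k(w)^2\le Ck^{-1/2}Q\log N$ for all $k$.  Squaring and summing
  over $k$, we obtain
  \begin{equation*}
    \|w\|_4^2\le C\log^{3/2}N\left(\eta+\theta B^2\log^2N\,\|w\|_4^2\right).
  \end{equation*}
  Since $\theta B^2\le N^{-\epsilon/10}$, the last term can be absorbed
  into the left-hand side, which proves \eqref{eq:quasi}.

  An element of the range of $1_J(X)$ has the form $w_1+iw_2$ with
  $w_1,w_2\in\cH$ in the same range.  Applying \eqref{eq:quasi} to both
  gives the bound on $\beta(\eta)$.
\end{proof}

\subsection{Proof of the main results}

We first alternate Lemma~\ref{lem:sce} and Proposition~\ref{prop:quasi}
down to the scale $N^{-1/2}$.  At that point individual eigenvectors are
under control, and Lemma~\ref{lem:sce} alone takes us the rest of the
way.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
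  Fix a small $\delta\in(0,\epsilon/50)$ such that $1/(2\delta)$ is an
  integer, and let $\eta_j=N^{-j\delta}$.  We show by induction that for
  $H=X$ and $0\le j\le1/(2\delta)$ we have $\beta(\eta_j)\le2\log^2N$
  with overwhelming probability.  The case $j=0$ holds because
  $\|w\|_4\le\|w\|_2$.  If the claim holds for some $j<1/(2\delta)$, then
  Lemma~\ref{lem:windows} gives
  \begin{equation*}
    \gamma(\eta_{j+1})\le\beta(\eta_{j+1})\le B:=2N^\delta\log^2N.
  \end{equation*}
  Lemma~\ref{lem:sce} yields $\nu(\eta_{j+1})\le4$, and then
  Proposition~\ref{prop:quasi} yields the claim for $j+1$.  In the final
  step we obtain \eqref{eq:quasi} with $\eta=N^{-1/2}$.

  Now let $0\le t\le N^{-3/2}$ and $H=X_t$.  With overwhelming
  probability $\|X_t-X\|\le N^{-1/2}$, and so each eigenvector $u_i$ of
  $X_t$ satisfies $\|(X-\lambda_i)u_i\|_2\le N^{-1/2}$.  By
  \eqref{eq:quasi},
  \begin{equation}
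    \label{eq:deloct}
    \max_i\|u_i\|_4^2\le N^{-1/2}\log^2N.
  \end{equation}
  For $t=0$ this is part (1) of the theorem.

  By \eqref{eq:deloct} and Lemma~\ref{lem:windows}(2), we have
  $\gamma\le\nu\log^2N$ on all scales.  We run a second induction,
  starting from $\nu(1)\le1$.  If $\nu(\eta_j)\le4$, then
  $\gamma(\eta_{j+1})\le4N^\delta\log^2N$.  Lemma~\ref{lem:sce} then gives
  $\nu(\eta_{j+1})\le4$ with overwhelming probability, as long as
  $\eta_{j+1}\ge N^{3\delta}/d$.  The last scale reached is at most
  $N^{4\delta}/d$, so $\nu(1/d)\le4N^{4\delta}$.  Since $\delta$ is
  arbitrarily small,
  \begin{equation}
    \label{eq:wegner}
    \nu(1/d)\prec1\quad\text{and}\quad\gamma(1/d)\prec1
    \qquad\text{for }H=X_t,\quad 0\le t\le N^{-3/2}.
  \end{equation}

  Thus \eqref{eq:sce} holds with $B=1$ for all $\eta\in[1/d,\log N]$, and
  by a grid argument it holds for all of them simultaneously.  For
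  $|E|\le2-\kappa$ we have
  \begin{equation*}
    |m-1/\msc|\ge\Im(-1/\msc)=\Im(z+\msc)\ge c.
  \end{equation*}
  Dividing $1+zm+m^2=(m-\msc)(m-1/\msc)$ by the second factor proves
  part (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  It suffices to treat products $O(x)=\phi_1(x_1)\cdots\phi_\ell(x_\ell)$
  of smooth compactly supported functions.  Indeed, a general $O$ is
  approximated by linear combinations of such products, with an error
  bounded by an arbitrarily small multiple of one fixed nonnegative
  product.  Put $t_*=d^{-1+\epsilon/20}$, and note that
  $t_*\le N^{-3/2}$.

  We first compare $X$ with $X_{t_*}$.  By inclusion and exclusion,
  $F(H)=S_O(H;E,\rsc(E))$ is a fixed polynomial in finitely many
  statistics $\tr f(H)$, where $f(\lambda)=\phi(d(\lambda-E))$ and $\phi$
  is smooth and compactly supported.  Differentiating in $t$ and
  integrating by parts in $X$ and in $W$, we find
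  \begin{equation}
    \label{eq:interp}
    \frac{\partial}{\partial t}\,\E F(X_t)=\frac{e^{-t}}{2}\,\E\Big[
    \sum_jD^2F(X_t)[Y_j^0,Y_j^0]
    -\sum_{s,\alpha}D^2F(X_t)[Y_{s\alpha},Y_{s\alpha}]\Big].
  \end{equation}
  In the eigenbasis of $X_t$, the first two derivatives of $\tr f$ in a
  direction $Y$ are
  \begin{equation*}
    \sum_if'(\lambda_i)\langle u_i,Yu_i\rangle
    \qquad\text{and}\qquad
    \sum_{i,j}\frac{f'(\lambda_i)-f'(\lambda_j)}{\lambda_i-\lambda_j}\,
    \langle u_i,Yu_j\rangle^2,
  \end{equation*}
  where the quotient means $f''(\lambda_i)$ if $\lambda_i=\lambda_j$.
  The bracket in \eqref{eq:interp} is therefore a finite sum of terms,
  each of which is a polynomial in the statistics $\tr f$ multiplied by
  an expression of one of the forms
  \begin{gather}
    \label{eq:type1}
    \sum_{i,j}f_1'(\lambda_i)f_2'(\lambda_j)\,(K_0-K)(u_i,u_i;u_j,u_j),\\
    \label{eq:type2}
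    \sum_{i,j}\frac{f'(\lambda_i)-f'(\lambda_j)}{\lambda_i-\lambda_j}\,
    (K_0-K)(u_i,u_j;u_i,u_j).
  \end{gather}

  By \eqref{eq:Kclose} and \eqref{eq:deloct}, every value of $K_0-K$ here
  is $\prec\theta/d$.  By \eqref{eq:wegner}, the number of eigenvalues in
  the support of $f$ is $\prec1$.  Hence $\tr f\prec1$, and since
  $|f'|\le Cd$, the sum \eqref{eq:type1} is $\prec\theta d$.  In
  \eqref{eq:type2} the quotient vanishes unless one of the two
  eigenvalues, say $\lambda_i$, lies in the support of $f$.  In that case
  its modulus is at most $Cd\,|G_j|$, where $G$ is taken at the point
  $z=E+\sqrt{-1}/d$.  Lemma~\ref{lem:windows}(3) gives
  $\sum_j|G_j|\prec d$, so \eqref{eq:type2} is also $\prec\theta d$.  All
  terms have deterministic bounds polynomial in $N$, so these estimates
  pass to the expectation.  For every $\delta>0$ we obtain
  \begin{equation}
    \label{eq:compare}
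    |\E F(X_{t_*})-\E F(X)|\le N^\delta\theta\,d\,t_*
    \le N^{\delta-\epsilon/4+\epsilon/10}\log^5N,
  \end{equation}
  which tends to zero when $\delta$ is small.

  It remains to find the statistics of $X_{t_*}$.  Condition on $U$ and
  write $X_{t_*}-E=A+\sqrt\tau\,W$, where $A=e^{-t_*/2}X-E$ and
  $\tau=1-e^{-t_*}$.  Let $\eta_*=d^{-1+\epsilon/40}$ and $h=d^{-1/4}$.
  By Theorem~\ref{thm:local}(2), with overwhelming probability the
  Stieltjes transform $m_A$ of the spectrum of $A$ satisfies
  \begin{equation}
    \label{eq:mA}
    |m_A(\zeta)-\msc(E+\zeta)|\le N^{-c}
    \qquad\text{for }|\Re\zeta|\le h,\quad\eta_*\le\Im\zeta\le10.
  \end{equation}
  On this event Theorem~\ref{thm:LSY} applies with $\sigma=\epsilon/80$.
  It shows that the conditional expectation of
  $S_O(X_{t_*};E,\rho_\tau(0))$ tends to $\int OR_\ell$ uniformly.

  To identify $\rho_\tau(0)$, let $0<y\le\tau$.  By \eqref{eq:mA}, the map
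  $\mu\mapsto m_A(iy+\tau\mu)$ sends the closed disk of radius
  $\frac12\Im\msc(E)$ about $\msc(E)$ into a concentric disk of radius
  $O(N^{-c})$.  It has a fixed point there, which must be the solution
  $m_\tau(iy)$ of \eqref{eq:freeconv}.  Letting $y\to0$ gives
  $\rho_\tau(0)=\rsc(E)+O(N^{-c})$.  By \eqref{eq:wegner} and the
  smoothness of $O$, replacing $\rho_\tau(0)$ by $\rsc(E)$ changes $S_O$
  by an amount $\prec N^{-c}$.  The exceptional events are negligible
  because $|S_O|\le Cd^\ell$.  We conclude that
  $\E F(X_{t_*})\to\int OR_\ell$, and \eqref{eq:compare} completes the
  proof.
\end{proof}

\appendix

\section{Results quoted from the literature}
\label{sec:quoted}

\subsection{Weingarten calculus}

For $\omega\in S_4$ and $a_1,\ldots,a_4\in M_N$, let
\begin{equation}
  \label{eq:Tromega}
  \Tr_\omega(a_1,\ldots,a_4)=\sum_{p_1,\ldots,p_4=1}^N\
  \prod_{j=1}^4(a_j)_{p_jp_{\omega(j)}}.
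\end{equation}
This is a product of traces, one for each cycle of $\omega$.  If $V$ is
Haar distributed in $U(N)$ and $N\ge4$, then \cite{CS}
\begin{equation}
  \label{eq:weingarten}
  \E\prod_{j=1}^4\Tr(a_jVxV^*)=\sum_{\omega,\pi\in S_4}
  \Wg(\omega^{-1}\pi)\,\Tr_\omega(a_1,\ldots,a_4)\,\Tr_\pi(x,x,x,x).
\end{equation}
The Weingarten function satisfies $\Wg(\mathrm{id})=O(N^{-4})$, and
$\Wg(\pi)=O(N^{-5})$ for $\pi\ne\mathrm{id}$.

\subsection{Concentration of measure}

Equip $U(N)^r$ with the distance
$\dist(U,U')=(\sum_s\|U_s-U_s'\|_2^2)^{1/2}$.  There is an absolute
constant $c>0$ such that every real $L$-Lipschitz function $F$ satisfies
\cite[Corollary~17]{MM}
\begin{equation}
  \label{eq:conc}
  \Prob(|F-\E F|\ge y)\le2e^{-cNy^2/L^2},\qquad y>0.
\end{equation}
Applied to the distance from a set $\cG$ with $\Prob(\cG)\ge1/2$, this
gives, with other absolute constants,
\begin{equation}
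  \label{eq:concsets}
  \Prob(\dist(U,\cG)\ge y)\le Ce^{-cNy^2}.
\end{equation}

\subsection{Dyson Brownian motion}

Let $A$ be a real symmetric $d\times d$ matrix, and put
$m_A(\zeta)=\frac1d\tr(A-\zeta)^{-1}$.  For $\tau>0$ and $\Im\zeta>0$,
the equation
\begin{equation}
  \label{eq:freeconv}
  m_\tau(\zeta)=m_A\big(\zeta+\tau m_\tau(\zeta)\big)
\end{equation}
has a unique solution with positive imaginary part.  It is the Stieltjes
transform of a continuous density $\rho_\tau$, the free convolution of
the spectral distribution of $A$ with a semicircle law of variance $\tau$
\cite{Bia}.  The following is the case of \cite[Theorem~2.2]{LSY} that we
need.  It is stated there for diagonal $A$, which is no restriction since
the GOE is orthogonally invariant.

\begin{theorem}[Landon, Sosoe and Yau]
  \label{thm:LSY}
  Fix $\sigma,c_0,C_0>0$.  Suppose that
  \begin{equation*}
    d^{-1+\sigma}\le\eta_*,\qquad d^\sigma\eta_*\le h\le d^{-\sigma},\qquad
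    d^\sigma\eta_*\le\tau\le d^{-\sigma}h^2.
  \end{equation*}
  Let $A$ be deterministic, with $\|A\|\le d^{C_0}$ and
  $c_0\le\Im m_A(\zeta)\le C_0$ for $|\Re\zeta|\le h$ and
  $\eta_*\le\Im\zeta\le10$.  Then, for every smooth compactly supported
  $O$ on $\mathbb{R}^\ell$,
  \begin{equation*}
    \E\,S_O\big(A+\sqrt\tau\,W;0,\rho_\tau(0)\big)
    -\E\,S_O\big(W;0,\rsc(0)\big)\longrightarrow0
  \end{equation*}
  as $d\to\infty$, uniformly in $A$.
\end{theorem}

\section{Uniform bounds on regular and irregular traces}
\label{sec:uniform}

Here we prove Lemma~\ref{lem:uniform}.  Let $\cB_k$ be the set of
matrices in $M_N$ of rank at most $k$ and operator norm at most $1$.
Each of them is a product $pq^*$ of two $N\times k$ contractions.  By the
usual volume argument, for $0<\delta<1$ every subset of $\cB_k$ contains
a $\delta$-net, in operator norm, of cardinality at most
\begin{equation}
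  \label{eq:net}
  (C/\delta)^{4Nk}.
\end{equation}

\begin{lemma}
  \label{lem:ranks}
  Let $\Theta$ be $\Treg$ or $\Tirr$.  With overwhelming probability the
  following holds for all $k_j\le N$ and all arguments $w_j\in\cB_{k_j}$.
  If $k_-$ and $k_+$ are the smallest and the largest of the $k_j$, then
  \begin{equation}
    \label{eq:ranks}
    |\Theta-\E\Theta|\le C\min\Big\{k_-,\ \sqrt{k_-k_+\,r^{-1}\log N}\Big\}.
  \end{equation}
\end{lemma}

\begin{proof}
  Each trace is the trace of a contraction of rank at most $k_-$, which
  gives the first bound.  For the second, fix the arguments and replace
  the occurrences of $U_s$ by $U_s'$ one at a time.  Each replacement
  changes the trace by at most $\sqrt{k_-}\,\|U_s-U_s'\|_2$.  Thus
  $\Theta$ is Lipschitz on $U(N)^r$ with constant $4\sqrt{k_-/r}$.  We
  apply \eqref{eq:conc} to its real and imaginary parts and find
  \begin{equation*}
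    \Prob\Big(|\Theta-\E\Theta|\ge C_3\sqrt{k_-k_+\,r^{-1}\log N}\Big)
    \le4e^{-cC_3^2Nk_+\log N}.
  \end{equation*}
  Take nets of the sets $\cB_{k_j}$ with $\delta=(Nr)^{-2}$.  By
  \eqref{eq:net} and \eqref{eq:range}, they provide at most
  $e^{CNk_+\log N}$ choices of arguments.  For large $C_3$ we may take a
  union bound over these choices and over the $k_j$.  Moving the
  arguments to the nets changes $\Theta$ and $\E\Theta$ by at most
  $4N\delta$, which is negligible.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:uniform}]
  The singular values of any $w\in M_N$ satisfy
  $\sigma_k(w)\le k^{-1/p}\|w\|_p$.  Grouping together those with indices
  in $[k,2k)$, we can write
  \begin{equation}
    \label{eq:dyadic}
    w=\|w\|_p\sum_kk^{-1/p}\,w^{(k)},\qquad w^{(k)}\in\cB_k,
  \end{equation}
  where $k$ runs over the powers of two not exceeding $N$.

  For $\Treg$ we use \eqref{eq:dyadic} with $p=2$ in both arguments,
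  together with the second bound in \eqref{eq:ranks}.  There are at most
  $C\log^2N$ terms, each bounded by
  $C(r^{-1}\log N)^{1/2}\|a\|_2\|b\|_2$.  This proves \eqref{eq:unifreg}.

  For $\Tirr$ we bound the minimum in \eqref{eq:ranks} by the geometric
  mean, which is
  \begin{equation*}
    \big(k_-^3k_+\,r^{-1}\log N\big)^{1/4}
    \le(k_1k_2k_3k_4)^{1/4}\,\big(r^{-1}\log N\big)^{1/4}.
  \end{equation*}
  The first factor on the right cancels the weights in \eqref{eq:dyadic}
  with $p=4$.  There are at most $C\log^4N$ terms, and
  \eqref{eq:unifirr} follows.
\end{proof}

\section{Classifying the permutations in the fourth moment}
\label{sec:fourth}

Here we prove Lemma~\ref{lem:fourth}.  The first estimate follows from
\eqref{eq:schur} and Lemma~\ref{lem:windows}(3), because
\begin{equation*}
  \E\|v\|_2^2=\sum_i|G_i|^2\,\E\langle u_i,VxV^*\rangle^2
  \le\frac1d\sum_i|G_i|^2.
\end{equation*}

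For the second, we treat the real and imaginary parts of $G$ separately.
So let $f$ be real with $|f|\le|G|$, and write $f_i=f(\lambda_i)$.  The
matrix $v=f(H)(VxV^*)$ is Hermitian, and \eqref{eq:weingarten} gives
\begin{equation}
  \label{eq:fourthsum}
  \E\|v\|_4^4=\E\Tr v^4=\sum_{\omega\in S_4}c_\omega Z_\omega,
\end{equation}
where
\begin{align*}
  c_\omega&=\sum_{\pi\in S_4}\Wg(\omega^{-1}\pi)\Tr_\pi(x,x,x,x),\\
  Z_\omega&=\sum_{i_1,\ldots,i_4}f_{i_1}f_{i_2}f_{i_3}f_{i_4}\,
  \Tr(u_{i_1}u_{i_2}u_{i_3}u_{i_4})\,
  \Tr_\omega(u_{i_1},u_{i_2},u_{i_3},u_{i_4}).
\end{align*}
Since the $u_i$ and $x$ are traceless, neither $\omega$ nor $\pi$ can
have a fixed point in a contributing term.  This leaves the cycle types
$2^2$ and $4^1$.  For these, $\Tr_\pi(x,x,x,x)$ equals $(\Tr x^2)^2\le1$
and $\Tr x^4\le4/k$ respectively.

\begin{lemma}
  \label{lem:pairings}
  If $\omega$ has cycle type $2^2$, then
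  $|c_\omega Z_\omega|\le C\beta(\eta)^2/(N\eta^2)$.
\end{lemma}

\begin{proof}
  Here $c_\omega=O(N^{-4})$.  By orthonormality of the $u_i$, the sum
  $Z_\omega$ equals either $\sum_{i,j}f_i^2f_j^2\Tr(u_i^2u_j^2)$ or
  $\sum_{i,j}f_i^2f_j^2\Tr(u_iu_ju_iu_j)$.  In both cases
  \eqref{eq:crossing} and Lemma~\ref{lem:windows} give
  \begin{equation*}
    |Z_\omega|\le\|\Gamma(|G|^2)\|_2^2
    \le CN^3\gamma(\eta)^2\eta^{-2}\le CN^3\beta(\eta)^2\eta^{-2}.
    \qedhere
  \end{equation*}
\end{proof}

\begin{lemma}
  \label{lem:cycles}
  If $\omega$ has cycle type $4^1$, then
  $|c_\omega Z_\omega|\le C\beta(\eta)^4k^{-1}\log^4N$.
\end{lemma}

\begin{proof}
  The term $\pi=\omega$ contributes $O(N^{-4}/k)$ to $c_\omega$, and the
  others contribute $O(N^{-5})$.  As $k\le N$, we get
  $c_\omega=O(N^{-4}/k)$.  To estimate $Z_\omega$, we insert
  \eqref{eq:Tromega} and sum over $i_1,\ldots,i_4$ first, using
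  $\sum_if_i(u_i)_{pq}\,u_i=f(H)(e_qe_p^*)$.  This gives
  \begin{equation*}
    Z_\omega=\sum_{p_1,\ldots,p_4=1}^N
    \Tr\prod_{j=1}^4f(H)\big(e_{p_{\omega(j)}}e_{p_j}^*\big).
  \end{equation*}
  Matrix units have all Schatten norms equal to $1$.  By H\"older's
  inequality and Lemma~\ref{lem:windows}(3),
  \begin{equation*}
    |Z_\omega|\le N^4\|f(H)\|_{4/3\to4}^4\le CN^4\beta(\eta)^4\log^4N.
    \qedhere
  \end{equation*}
\end{proof}

Substituting Lemmas~\ref{lem:pairings} and~\ref{lem:cycles} into
\eqref{eq:fourthsum} proves the second estimate of
Lemma~\ref{lem:fourth}.

\end{document}
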